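\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\renewcommand{\AA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mah}{\mathrm M}

\begin{document}

\title[Monic solvable polynomials]{On monic polynomials solvable by radicals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of irreducible monic integral polynomials of degree $n$ and height at most $H$ which are solvable by radicals is $O_n(H^C)$ for an absolute constant $C$. Using the uniform Bombieri--Lang theorem we show that every $C>4$ is admissible, which is best possible. We also find the exponent of growth for every iterated wreath product of symmetric groups, and prove the bound $O(H^{2+\eps})$ for every nilpotent Galois group.
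\end{abstract}

\maketitle

\section{Introduction}

For a transitive subgroup $G$ of $S_n$ with $n\ge2$, let $N(G,H)$ be the number of monic polynomials in $\ZZ[t]$ with coefficients in $[-H,H]$ whose Galois group is conjugate to $G$. If $A$ is a maximal subgroup of $B\le G$ and $A$ contains a point stabilizer, we call the permutation group induced by $B$ on $B/A$ a \emph{primitive component} of $G$. Our main result says that solvable polynomials of any degree are essentially no more numerous than quartics.

\begin{theorem}\label{thm:sharp}
Let $G\le S_n$ be transitive and let $\eps>0$. If $G$ is solvable then
\[
N(G,H)\ll_{n,\eps}H^{4+\eps},
\]
and for every $n$ divisible by $4$ there is a solvable $G$ with $N(G,H)\gg_n H^4$. For arbitrary $G$ we have $N(G,H)\ll_{n,\eps}H^{\kappa+\eps}$ whenever $\kappa\ge8$ and no primitive component of $G$ is $A_q$ or $S_q$ with $q>\kappa$.
\end{theorem}

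The upper bounds here use the uniform Bombieri--Lang theorem of Alp\"oge et al., which we quote from \cite[Theorem~2.16]{BP} and state in \S\ref{sec:slices}. According to \cite[Remark~2.17]{BP} its proof is so far available only in Lean, and we have not examined that proof. A reader who does not wish to rely on it should regard these upper bounds as conditional. The next two theorems do not depend on it.

Recall that a \emph{base} of a permutation group is a set of points whose pointwise stabilizer is trivial.

\begin{theorem}\label{thm:absolute}
For every solvable transitive $G\le S_n$ we have $N(G,H)\ll_nH^{C}$ with $C=2\cdot10^5$. More generally, for each $b$ there is a constant $C(b)$ such that $N(G,H)\ll_{n,b}H^{C(b)}$ whenever every primitive component of $G$ has a base of size at most $b$.
\end{theorem}

\begin{theorem}\label{thm:towers}
Let $G\le S_n$ be transitive, and let $k$ be the largest degree of a primitive component of $G$. Then $N(G,H)\ll_{n,\eps}H^{k+\eps}$. If $G$ is nilpotent then $N(G,H)\ll_{n,\eps}H^{2+\eps}$. If $G=S_{q_1}\wr\dots\wr S_{q_s}$ in its imprimitive action, then $k=\max q_i$ and
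\[
H^k\ll_n N(G,H)\ll_{n,\eps}H^{k+\eps}
\]
for large $H$.
\end{theorem}

For example, for each $s\ge1$ there are $H^{2+o(1)}$ algebraic integers of degree $2^s$ which are constructible by ruler and compass and whose minimal polynomial has height at most $H$.

These bounds may be compared with the following results. Bhattacharya and O'Desky \cite{BO} counted trace-one abelian cubics by root height and proposed to treat every abelian group; see \cite{OD} for cyclic groups. For the height used here, Bhargava \cite{Bh} proved $N(G,H)\ll H^{n-1}$ for $G\neq S_n$. Chow and Dietmann showed that $N(D_4,H)\asymp H^2(\log H)^2$ \cite{CD1} and that there are $O(H^{3.91})$ irreducible solvable quintics \cite{CD2}. For imprimitive groups with $r$ blocks of size $m$, Bary-Soroker, Ben-Porath and Matei \cite{BBM} proved the bound $H^{m+r-1+\eps}$; see also \cite{Wi}.

The closest work is that of Ben-Porath \cite{BP}. He deduces from uniform Bombieri--Lang that $N(G,H)\ll H^7$ for primitive $G\ne A_n,S_n$, and he announces sharp bounds for a single system of blocks, which is the case $s=2$ of the last statement of Theorem~\ref{thm:towers}. His method of weights gives the exponent $3$ for regular groups, but it loses a constant at each level of a tower. For the Sylow $2$-subgroup of $S_{2^s}$ the best weights give the exponent $s+1$, whereas the true exponent is $2$. To our knowledge no exponent independent of the degree was known for solvable groups, or even for $2$-groups.

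\subsection*{A relative counting problem}

A root of a polynomial with group $G$ generates a tower of fields whose steps are governed by the primitive components of $G$. We therefore count polynomials of degree $q$ with a given Galois group over a number field $F$, with coefficients in a box. The discriminant of $F$ may be a large power of $H$, so the box usually holds far fewer integers than its volume suggests. We need bounds which reflect this and are uniform in $F$. We prove one by a determinant method in which sumsets take the place of determinants (\S\ref{sec:sumsets}), and a sharper one by slicing (\S\ref{sec:slices}).

\subsection*{Passing from steps to towers}

Multiplying the bounds for the individual steps would give an exponent growing with the number of steps. We avoid this in two ways. For Theorems~\ref{thm:sharp} and~\ref{thm:towers} we shrink a box until it barely generates the field, in the way one subtracts points from a linear system on a curve. This shows that the exponent of a tower is the \emph{maximum} of suitable exponents for its steps (\S\ref{sec:max}). For Theorem~\ref{thm:absolute} we use an analogue of Castelnuovo's genus bound to show that the costs of the successive steps decay geometrically.

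\subsection*{Further remarks}

A polynomial of root height at most $R$ has coefficients $O(R^n)$. Theorem~\ref{thm:sharp} thus gives $O(R^{4n+\eps})$ irreducible solvable polynomials for the height of \cite{BO}, out of a total of order $R^{n(n+1)/2}$. We do not obtain asymptotic formulas, and for an individual group the true exponent may be smaller than ours.

\section{Boxes in number fields}\label{sec:boxes}

In this section we fix notation and prove two estimates. Number fields are subfields of $\Qbar\subset\CC$, and $D_K$ is the absolute value of the discriminant of $K$. Implied constants, and constants denoted $c$, may depend on degrees and on $\eps$ but not on the fields. The value of $\eps$ may change from line to line.

Let $K$ have degree $n$. A \emph{box} of $K$ is a family $u=(u_\tau)$ of real numbers $u_\tau\ge1$, indexed by the embeddings $\tau\colon K\to\CC$, with $u_{\bar\tau}=u_\tau$. Products and inequalities of boxes are taken entrywise. We set
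\[
|u|=\prod_\tau u_\tau,\qquad L(u)=\{\xi\in O_K:|\tau\xi|\le u_\tau\text{ for all }\tau\},\qquad h(u)=\#L(u),
\]
and we let $n\rho(u)$ be the dimension of the $\QQ$-span of $L(u)$. A box is \emph{dyadic} if its entries are powers of two, and \emph{generating} if $L(u)$ generates the field $K$. There are $O(X^\eps)$ dyadic boxes with $|u|\le X$. For a subfield $F$, the box $N_{K/F}u$ has entry $\prod_{\tau|\upsilon}u_\tau$ at the embedding $\upsilon$ of $F$. Thus $|N_{K/F}u|=|u|$.

We use two standard facts repeatedly. If $u$ is generating, then $L(cu)$ contains a primitive element of $K$. If $\alpha\in L(u)$ is primitive, then the coefficients of its minimal polynomial over $F$ lie in $L(2^nN_{K/F}u)$ and generate $F$.

An algebraic integer $\alpha$ of degree $n$ and Mahler measure $\Mah(\alpha)$ lies in $L(u)$ for a dyadic box $u$ of $\QQ(\alpha)$ with $|u|\le2^n\Mah(\alpha)$. The roots of the polynomials counted by $N(G,H)$ have $\Mah(\alpha)\ll H$.

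\begin{lemma}\label{lem:box}
Let $s$ and $u$ be boxes of $K$.
\begin{enumerate}
\item If $s\le u$ then $h(u)\ll h(s)|u|/|s|$. In particular $h(cu)\ll h(u)\ll|u|$.
\item We have $h(s)h(u)\ll|su|^\eps h(su)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The region of $K\otimes\RR$ defined by $u$ is covered by $O(|u|/|s|)$ sets of diameter at most $s_\tau$ at each $\tau$. Each of these contains at most $h(s)$ integers, which gives (1).

A nonzero element of $L(su)$ has $O(|su|^\eps)$ ideal divisors. An ideal has $O((\log2|s|)^n)$ generators $\beta\in L(s)$, because all the numbers $\log|\tau\beta|$ are $O(\log2|s|)$ and only $O(1)$ units have all their conjugates bounded by $2$. Multiplication $L(s)\times L(u)\to L(su)$ therefore has fibres of size $O(|su|^\eps)$ over nonzero elements, which gives (2).
\end{proof}

The next lemma is the analogue of Castelnuovo's bound. It rests on Kneser's theorem for fields \cite{HLX}: if $U,V$ are nonzero $\QQ$-subspaces of $K$, if $UV$ is the span of their products, and if $E$ is the subfield $\{\xi:\xi UV\subset UV\}$, then $\dim UV\ge\dim U+\dim V-\dim E$. This theorem was applied to successive minima in \cite{Ve}.

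\begin{lemma}\label{lem:castelnuovo}
If $u$ is a generating box of $K$, then $D_K\ll|u|^{4/\rho(u)}$.
\end{lemma}

\begin{proof}
Let $V\ni1$ be the span of $L(u)$ and let $r=\dim V$. Suppose that $V^{j+1}\ne K$, and let $E\ne K$ be its stabilizer. Since $V$ generates $K$, the $E$-space $VE$ is larger than $E$, so $\dim VE\ge2\dim E$. Kneser's theorem for $V^jE$ and $VE$ gives
\[
\dim V^{j+1}\ge\dim V^j+\tfrac12\dim VE\ge\dim V^j+r/2.
\]
Hence $V^j=K$ for $j=\lfloor2n/r\rfloor$. Thus $L(u^j)$ contains a basis of $K$, and its determinant shows that $\sqrt{D_K}\le n!\,|u|^j$.
\end{proof}

\section{A maximum principle}\label{sec:max}

In this section we reduce the count for $G$ to counts for its primitive components. For a transitive group $P\le S_q$ and a box $u$ of a number field $F$, let $\mathcal P(u)$ be the set of monic polynomials of degree $q$ with coefficients in $L(u)$ and Galois group $P$ over $F$.

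\begin{definition}
Let $\kappa\ge2$. The group $P$ is \emph{$\kappa$-small} if $q\le\kappa$, or if
\[
\#\mathcal P(u)\ll h(u)^{\kappa-(\kappa-1)/q+\eps}
\]
for all $F$ and $u$, with a constant depending only on $q$, $[F:\QQ]$ and $\eps$.
\end{definition}

\begin{proposition}\label{prop:max}
Suppose that every primitive component of $G$ is $\kappa$-small, or that $G$ is nilpotent and $\kappa=2$. Then $N(G,H)\ll H^{\kappa+\eps}$.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the class of number fields whose Galois group satisfies the given hypothesis. It is closed under passing to subfields. Put
\[
S_n(X)=\sum_{(K,u)}h(u)^\kappa,
\]
where $K\in\mathcal K$ has degree $n$ and $u$ is a dyadic generating box with $|u|\le X$. Since $N(G,H)\le S_n(cH)$, it suffices to show that $S_n(X)\ll X^{\kappa+\eps}$. This is clear for $n=1$, and we use induction on $n$.

Call $(K,s)$ \emph{minimal} if $s$ is minimal among the dyadic generating boxes of $K$. Every $u$ in the sum lies above a minimal $s$, and $h(u)\ll Xh(s)/|s|$ by Lemma~\ref{lem:box}. It is therefore enough to prove, for each power of two $Y$, that
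\begin{equation}\label{eq:minimal}
\sum_{(K,s)\text{ minimal},\ |s|=Y}h(s)^\kappa\ll Y^{\kappa+\eps}.
\end{equation}
If $Y=1$ then $K$ is generated by roots of unity and the sum is $O(1)$.

Let $Y>1$, and obtain $s'$ by halving $s$ at one place where $s_\tau>1$. By minimality $L(s')$ lies in a maximal proper subfield $F$ of $K$. Let $q=[K:F]$, and define dyadic boxes of $F$ by
\[
u=N_{K/F}s,\qquad m_\upsilon=\min_{\tau|\upsilon}s_\tau .
\]
Write $A=h(u)$ and $\mu=h(m)$. We have $L(s')\subset L(s)\cap F=L(m)$ and $m^q\le u$, so Lemma~\ref{lem:box} gives
\begin{equation}\label{eq:mu}
h(s)\ll\mu\le A\ll Y,\qquad\mu^q\ll Y^\eps A.
\end{equation}
We claim that a given triple $(F,u,m)$ arises from $O(Y^\eps(A/\mu)^\kappa)$ fields $K$. Granting this, the left side of \eqref{eq:minimal} is $\ll Y^\eps\sum_{(F,u)}h(u)^\kappa$. Since $cu$ is a generating box of $F$ for a suitable power of two $c$, the bound \eqref{eq:minimal} follows by induction.

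To prove the claim, choose a primitive element in $L(cs)$ and let $\alpha$ run over its $\mu$ translates by elements of $L(m)$. Their minimal polynomials $t^q+a_1t^{q-1}+\dots+a_q$ over $F$ have distinct coefficients $a_1$, and
\[
a_1\in L(cu/m^{q-1}),\qquad a_2,\dots,a_q\in L(cu).
\]
By Lemma~\ref{lem:box} there are $O(Y^\eps A/\mu^{q-1})$ possibilities for $a_1$ and $O(A)$ for each other coefficient. Each polynomial belongs to at most $q$ fields. There are three cases.

If $q\le\kappa$, the number of fields is $\ll\mu^{-1}\cdot Y^\eps A\mu^{1-q}\cdot A^{q-1}\le Y^\eps(A/\mu)^\kappa$.

If $q>\kappa$ and the group of $K/F$ is $\kappa$-small, the number of fields is $\ll\mu^{-1}A^{\kappa-(\kappa-1)/q+\eps}$. This is $\ll Y^\eps(A/\mu)^\kappa$ by \eqref{eq:mu}.

In the nilpotent case $K/F$ is cyclic of prime degree. Let $t^q+b_2t^{q-2}+\dots+b_q$ be the minimal polynomial of $q\alpha+a_1$ over $F$, and let $j$ be least with $b_j\ne0$. Since $b_i-q^ia_i$ is a polynomial in $a_1,\dots,a_{i-1}$, the triple $(j,a_1,a_j)$ determines $b_j$. A prime of $F$ which ramifies in $K$ is totally ramified. The conjugates of $\alpha$ are then congruent modulo the prime above it, so it divides $b_j$. Thus every rational prime ramified in $K$ divides $D_F|N_{F/\QQ}b_j|$, a positive integer which is $\ll Y^{O(1)}$ by Lemma~\ref{lem:castelnuovo}.

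Let $\omega$ be the number of prime factors of this integer. By the Kronecker--Weber and Burnside basis theorems, the Galois group of the maximal pro-$p$ extension of $\QQ$ unramified at all other finite primes is generated by $\omega+2$ elements. Hence at most $c^{\omega+1}\ll Y^\eps$ fields $K\in\mathcal K$ belong to each triple $(j,a_1,a_j)$. The number of fields is therefore $\ll\mu^{-1}\cdot Y^\eps A\mu^{1-q}\cdot A\le Y^\eps(A/\mu)^2$.
\end{proof}

\section{Varieties containing vectors of roots}\label{sec:spread}

In this section and the next two we fix a number field $F$ of degree $\nu$, a box $u$ of $F$, and a transitive group $P\le S_q$. For each polynomial in $\mathcal P(u)$, order the roots as a vector $y\in\Qbar^{\,q}$ whose Galois orbit over $F$ is $Py$. Let $\Sigma$ be the set of these vectors, so that $\#\Sigma=\#\mathcal P(u)$.

Varieties are reduced and may be reducible, and the degree of a variety is the sum of the degrees of its geometric components. The word \emph{bounded} means bounded in terms of $\nu$, $q$ and the integers $b$ and $M$ introduced later. By B\'ezout's theorem, a variety has bounded degree if and only if it is cut out by polynomials of bounded degree. This property passes to components, intersections and singular loci, and to preimages and closures of images under polynomial maps of bounded degree. If $Z\subset\AA^q$ has bounded degree, the Schwartz--Zippel bound for its image under the elementary symmetric functions gives
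\begin{equation}\label{eq:trivial}
\#(\Sigma\cap Z)\ll h(u)^{\dim Z}.
\end{equation}

\begin{definition}
Let $\Lambda\ge2$ and let $Z\subset\AA^q$ be an $F$-irreducible variety. A nonempty set $\Sigma'\subset\Sigma\cap Z$ is \emph{$\Lambda$-spread on $Z$} if every proper $F$-subvariety of $Z$ of degree at most $\Delta(\deg Z)$ contains at most $\#\Sigma'/\Lambda$ points of $\Sigma'$.
\end{definition}

Every subvariety to which we apply this definition has degree bounded in terms of $\deg Z$ and $\nu,q,b,M$, independently of $\Delta$. We fix a function $\Delta$ large enough to include them all. Conditions of this kind are familiar from the work of Larsen and Pink \cite{LP}.

\begin{lemma}\label{lem:regular}
Let $\Sigma'\subset\Sigma$ be a nonempty set lying on an $F$-variety $Z_0$ of bounded degree, and let $\Lambda\ge2$. Then some subset of size $\gg\Lambda^{-q}\#\Sigma'$ is $\Lambda$-spread on a subvariety of $Z_0$ of bounded degree.
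\end{lemma}

\begin{proof}
Pass to the $F$-irreducible component containing the most points. If these points are not spread on it, pass to a subvariety which violates the definition, and repeat. The dimension can drop at most $q$ times.
\end{proof}

\begin{lemma}\label{lem:matroid}
Let $\Sigma'$ be $\Lambda$-spread on $Z$. Then $Z$ is $P$-stable, and $P$ permutes its geometric components transitively. There is a smooth point $p\in\Sigma'$ of $Z$ with the following property: if the forms $(dy_i)_{i\in I}$ are independent on $T_pZ$, then so are the forms $(dy_i)_{i\in\sigma I}$ for every $\sigma\in P$.
\end{lemma}

\begin{proof}
For $y\in\Sigma'$ the set $Py$ is a Galois orbit, so it lies in $Z$. Thus $\Sigma'\subset Z\cap\sigma Z$ for $\sigma\in P$, which forces $\sigma Z=Z$. The singular locus is a proper $F$-subvariety, so some $p\in\Sigma'$ is smooth. It lies on a unique geometric component $Z_1$. If a Galois automorphism $\gamma$ and an element $\sigma\in P$ satisfy $\gamma p=\sigma p$, then $\gamma Z_1=\sigma Z_1$ and $\gamma(T_pZ)=\sigma(T_pZ)$. Every $\gamma$ and every $\sigma$ occurs in such a pair. The Galois group is transitive on the components and preserves independence of coordinate forms, so the lemma follows.
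\end{proof}

\section{Sumsets and the determinant method}\label{sec:sumsets}

In this section we prove the bound needed for Theorem~\ref{thm:absolute}. Choose $\delta_b\ge300$ so that
\begin{equation}\label{eq:deltab}
\delta\ge4(b+4)(1+\log_2\delta)\qquad\text{for all }\delta\ge\delta_b,
\end{equation}
and put $c_b=\delta_b+1411$. We may take $\delta_4=300$.

\begin{proposition}\label{prop:step}
Suppose that $P$ has a base of size at most $b$, and let $w=q^{2b+1}u^{b+1}$. Then
\[
\#\mathcal P(u)\ll|w|^{c_b\rho(w)+\eps}.
\]
\end{proposition}

Note that $|P|\le q^b$. Let $\phi\colon\AA^q\to\AA^N$ have as its coordinates the invariants $\sum_{\sigma\in P}\sigma(y_1^{e_1}\cdots y_q^{e_q})$ with $0\le e_i\le b+1$. For $f\in\mathcal P(u)$ the Mahler measure of $\tau f$ is at most $qu_\tau$, by Landau's inequality. Hence $\phi(\Sigma)\subset L(w)^N$. We write $\ell(Z)$ for the dimension of the affine span of $\phi(Z)$.

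\begin{lemma}\label{lem:span}
Let $\Sigma'$ be $\Lambda$-spread on a variety $Z$ of dimension $\delta\ge1$. Then $\phi(Z)$ is geometrically irreducible and
\[
\ell(Z)+1\ge q^{-b}\max(2,q/\delta)^\delta.
\]
\end{lemma}

\begin{proof}
Irreducibility follows from Lemma~\ref{lem:matroid}. Let $W\subset E=F(Z)$ be the $F$-span of the squarefree monomials in $y_1,\dots,y_q$. We first show that $\dim W\ge\max(2,q/\delta)^\delta$.

Let $p$ be as in Lemma~\ref{lem:matroid}, and let $\lambda_i=dy_i$ on $T_pZ$. Taking initial forms of the functions $\prod_{i\in I}(y_i-p_i)$ at $p$ shows that $\dim W$ is at least the dimension of the span of the products $\prod_{i\in I}\lambda_i$. That dimension is at least the number of sets $I$ for which $(\lambda_i)_{i\in I}$ is independent (cf.~\cite{PSS}). This follows by induction on the number of forms. Indeed, if $\lambda_q\neq0$, restriction to $\ker\lambda_q$ kills $\lambda_q$ times the span for $\lambda_1,\dots,\lambda_{q-1}$, and it maps onto the span for the restrictions of these forms.

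The forms have rank $\delta$, so there are at least $2^\delta$ independent sets. A set of rank $i$ meets each $P$-translate of a basis in at most $i$ elements. Averaging over $P$ shows that it has at most $iq/\delta$ elements. The number of bases is therefore at least
\[
\frac1{\delta!}\prod_{i=0}^{\delta-1}\Bigl(q-\frac{iq}\delta\Bigr)=(q/\delta)^\delta.
\]

Next we pass to invariants. The $y_i$ are distinct in $E$, so $E/E^P$ is Galois with group $P$, and it is generated by at most $b$ of the $y_i$. The coefficients of $\prod_{j\ne i}(t-y_j)$ span $E^P(y_i)$ over $E^P$, and they lie in $W$. Hence $E$ has an $E^P$-basis $g_1,\dots,g_{|P|}$ of polynomials of degree at most $b$ in each variable. The map $g\mapsto(\operatorname{Tr}_{E/E^P}(gg_i))_i$ is injective. For $g\in W$ its entries lie in the span of the coordinates of $\phi$ on $Z$, which has dimension $\ell(Z)+1$. Thus $\dim W\le|P|(\ell(Z)+1)$.
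\end{proof}

\begin{lemma}\label{lem:sumset}
In the situation of Lemma~\ref{lem:span} there is a bounded integer $j$ such that the $j$-fold sumset of $\phi(\Sigma')$ has $\gg\Lambda^{\ell(Z)/q}$ elements.
\end{lemma}

\begin{proof}
For an $F$-variety $Y\subset\AA^N$, let $p_j(Y)$ be the probability that $\phi(y^{(1)})+\dots+\phi(y^{(j)})\in Y$, where the $y^{(i)}$ are independent and uniform on $\Sigma'$. Put
\[
Y^+=\overline{Y-\phi(Z)},\qquad Y^-=\{\xi:\xi+\phi(Z)\subset Y\}.
\]
Both have degree bounded in terms of $\deg Y$ and $\deg Z$. Condition on the sum $\xi\in F^N$ of the first $j-1$ terms. The full sum cannot lie in $Y$ unless $\xi\in Y^+$. If $\xi\notin Y^-$, the last point must lie on a proper $F$-subvariety of $Z$. Therefore
\begin{equation}\label{eq:recursion}
p_j(Y)\le p_{j-1}(Y^-)+\Lambda^{-1}p_{j-1}(Y^+).
\end{equation}

Clearly $\dim Y^+\le\dim Y+q$ and $\dim Y^-\le\dim Y$. We claim that $\dim Y^-<\dim Y$ if $0\le\dim Y<\ell(Z)$. Otherwise let $Y_0$ be a geometric component of $Y^-$ of dimension $\dim Y$. The closure of $Y_0+\phi(Z)$ is irreducible and lies in $Y$, so it equals $Y_0+z$ for each $z\in\phi(Z)$. Thus $Y_0$ is stable under translation by differences of points of $\phi(Z)$. In characteristic zero it is then stable under their span, so $\dim Y_0\ge\ell(Z)$, a contradiction.

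Let $e=\lceil\ell(Z)/q\rceil$ and $j=e(q+1)$. Starting from a point $Y$, apply \eqref{eq:recursion} $j$ times. On a branch with fewer than $e$ plus signs the dimension stays at most $(e-1)q<\ell(Z)$, and there are more than $eq$ minus signs. Such a branch ends in the empty variety. Hence $p_j(Y)\le2^j\Lambda^{-e}$ for every point $Y$, and the lemma follows.
\end{proof}

We now follow Bombieri and Pila \cite{BoP} in cutting a variety into small pieces. We use the Yomdin--Gromov theorem \cite[Theorem~2.3 and Corollary~5.2]{PW} in the following form. A semialgebraic subset of $[-1,1]^{2q}$ of dimension $d$ is covered by the images of finitely many maps from cubes $(0,1)^{d'}$, $d'\le d$, whose derivatives of order at most $k$ are bounded by $1$. The number of maps depends only on $q$, $k$ and the complexity of the set.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $V$ be the span of $L(w)$, and put
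\[
r=\dim V,\qquad T=|w|^{1/\nu},\qquad Q=T^r=|w|^{\rho(w)}.
\]
A nonzero $\xi\in O_F$ has $\max_\tau|\tau\xi|/w_\tau\ge1/T$, since its norm is a nonzero integer. A packing argument in $V\otimes\RR$ gives $h(u)\le h(w)\ll Q$. By \eqref{eq:trivial} we may therefore assume that $Q$ is large.

Take a basis $\xi_1,\dots,\xi_r$ of $V$, and choose embeddings $\tau_1,\dots,\tau_r$ which maximize $|\det(\tau_i\xi_j/w_{\tau_i})|$. By Cramer's rule,
\begin{equation}\label{eq:separated}
\max_{i\le r}|\tau_i\xi|/w_{\tau_i}\ge1/(rT)\qquad\text{for }0\ne\xi\in V\cap O_F.
\end{equation}
Extend each $\tau_i$ to $\Qbar$. At the cost of a factor $O(|w|^\eps)$ we may restrict $\Sigma$ to those $y$ for which $s_{ij}/2<\max(1,|\tau_iy_j|)\le s_{ij}$, with given powers of two $s_{ij}$. Then $z_i(y)=(\tau_iy_j/s_{ij})_j$ lies in the unit polydisc and $\prod_js_{ij}\ll u_{\tau_i}$. Consequently
\[
\tau_i\phi(y)/w_{\tau_i}=\Phi_i(z_i(y))
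\]
for a polynomial map $\Phi_i$ with bounded degree and bounded coefficients.

Let $l\ge0$ be an integer with $\delta:=2^{-l}q\ge\delta_b$, and let $B=\max(2,2^l)$. Suppose that a nonempty set $\Sigma'\subset\Sigma$ lies on an $F$-variety $Z_0$ of bounded degree and dimension at most $\delta$. We claim that a proportion
\begin{equation}\label{eq:loss}
\gg Q^{-256/(\log B)^2-1/q}
\end{equation}
of $\Sigma'$ lies on an $F$-variety of bounded degree and dimension at most $\delta/2$.

Put $k=\lfloor\delta(\log B)^2/128\rfloor+1$ and $D=B^{\delta/4}$. The number of monomials of degree less than $k$ in $d\le2\delta$ variables is
\[
\binom{d+k-1}{d}=\sum_i\binom di\binom{k-1}i\le\exp\bigl(2\sqrt{d(k-1)}\bigr)\le D.
\]
For each $i\le r$, apply the Yomdin--Gromov theorem to the part of $z_i(Z_0)$ in the unit polydisc. Divide the parameter cubes into $O(T^{2\delta/k})$ cubes of side at most $T^{-1/k}$. Some subset $\Sigma''\subset\Sigma'$, of proportion $\gg Q^{-2\delta/k}\ge Q^{-256/(\log B)^2}$, has $z_i(\Sigma'')$ inside the image of a single small cube for every $i$.

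By Taylor's theorem, $\Phi_i(z_i(\Sigma''))$ lies within $O(1/T)$ of a bounded part of a real subspace of dimension at most $D$. The same is true of its $j$-fold sumset for bounded $j$. This sumset is therefore covered by $O(T^D)$ sets of diameter less than $1/(rT)$ in the supremum norm. By \eqref{eq:separated}, the $j$-fold sumset of $\phi(\Sigma'')$ has $O(Q^D)$ elements.

Now apply Lemma~\ref{lem:regular} to $\Sigma''$ with $\Lambda=Q^{1/q^2}$. A proportion $\gg Q^{-1/q}$ of $\Sigma''$ is $\Lambda$-spread on some $Z\subset Z_0$. Suppose that $\dim Z>\delta/2$. Since $q\le B\delta\le B^{1+\log_2\delta}$, the inequality \eqref{eq:deltab} gives $D\ge q^{b+4}$. By Lemma~\ref{lem:span},
\[
\ell(Z)\ge q^{-b}D^2-1\ge q^4D-1\ge q^3(D+1).
\]
Lemma~\ref{lem:sumset} then produces $\gg Q^{D+1}$ distinct sums, which is impossible for large $Q$. This proves the claim.

Starting from $Z_0=\AA^q$, apply the claim for $l=0,1,\dots$ until the dimension is less than $\delta_b$. There are at most $q$ steps, and the exponents lost in \eqref{eq:loss} add up to at most
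\[
1+\frac{256}{(\log2)^2}\Bigl(1+\frac{\pi^2}6\Bigr)<1411.
\]
By \eqref{eq:trivial} the last variety contains $O(Q^{\delta_b})$ points of $\Sigma$.
\end{proof}

\section{Slices of general type}\label{sec:slices}

In this section we prove the sharper bound needed for Theorem~\ref{thm:sharp}. We use the following three results.

\begin{enumerate}
\item[(BL)] (Alp\"oge et al.; see \cite[Theorem~2.16]{BP}.) For each $d$ there is a constant $C_d$ with the following property. If $X\subset\Qbar^{\,N}$ is cut out by polynomials of degree at most $d$, and $N\le d$, then $X\cap\QQ^N$ is covered by at most $C_d$ irreducible subvarieties of $X$. Each is cut out in degree at most $C_d$, and each is either a point or has positive dimension and is not of general type.
\item[(DW)] (Davidson and Wooley; see \cite[Lemma~2.18]{BP}.) Fix $d$. In a complex projective variety $X$, consider the union of the irreducible subvarieties of positive dimension and degree at most $d$ which are not of general type. If $X$ is irreducible and of general type, this union is not Zariski dense. If $X$ varies in a projective family, these unions form a constructible subset of the total space.
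\item[(V)] (Viehweg \cite{Vi}.) A fibre space whose base and general fibre are of general type is of general type.
\end{enumerate}

\begin{lemma}\label{lem:BLF}
Let $X\subset\AA^N$ be an $F$-variety, with $N$ and $\deg X$ bounded. Then $X(F)$ is covered by boundedly many irreducible subvarieties of $X_{\Qbar}$ of bounded degree, each of which is a point or has positive dimension and is not of general type.
\end{lemma}

\begin{proof}
Apply (BL) to the restriction of scalars of $X$, which over $\Qbar$ is linearly isomorphic to $\prod_\tau\tau X$. It suffices to show that a positive-dimensional irreducible subvariety $Z$ of a product is of general type if each of its projections is a point or of general type. We argue by induction on the number of factors. We may assume that $Z\subset Z_1\times Z'$ dominates both factors and that both are of general type. By (DW), the components of a general fibre of $Z\to Z_1$ are points or of general type. A generically finite cover of $Z_1$ is of general type, so the claim follows from Stein factorization and (V).
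\end{proof}

Following \cite{BP}, a system of \emph{weights} consists of rational numbers $c_{ij}=c_{ji}\ge0$ with $c_{ii}=0$, for $1\le i,j\le q$. Put $R=\max_i\sum_jc_{ij}$ and $c(g)=\sum_ic_{i,gi}$. The weights are \emph{admissible} for $P$ if $c(g)\ge2$ for all $g\ne1$ in $P$.

The slicing and the computation with root differences in the next lemma are adapted from \cite{BP}, where $F=\QQ$. To obtain a bound in terms of $h(u)$ which is uniform in $F$, we apply them to a high power of the variety.

\begin{lemma}\label{lem:slices}
Let $M\ge1$, and let $\Sigma'$ be $2M$-spread on a variety $Z$ of bounded degree and dimension $\delta\ge1$. Suppose that $c(g)\ge2$ for every $g\neq1$ in $P$, except possibly for involutions having at least $q-\delta+2$ two-cycles. Then
\[
\#\Sigma'\ll h(u)^{a+2/M},\qquad\text{where }a=\delta/q+R.
\]
\end{lemma}

\begin{proof}
Embed $\AA^q/P$ in affine space by a fixed set of generating invariants, and let $Y=Z/P$. By Lemma~\ref{lem:matroid}, $Y$ is geometrically irreducible. It has bounded degree, and $\Sigma'$ injects into $Y(F)$. Let $\pi\colon Y^M\to\AA^{qM}$ be the finite map which records the coefficients of $M$ polynomials. Choose a smooth projective model $X$ of $Y^M_\CC$ on which $\pi$ extends to a morphism to $\PP^{qM}$. Let $\mathcal H$ be the pullback of the hyperplane at infinity. It is big and base point free.

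\emph{Step 1: the class $K_X+(Ma+1)\mathcal H$ is $\QQ$-effective.} Let $Z_1$ be the geometric component through the point $p$ of Lemma~\ref{lem:matroid}, and let $\psi\colon X'\to X$ be the normalization of $X$ in $\CC(Z_1^M)$. This cover is Galois and its group lies in $P^M$. Write $y_{m,i}$ for the $i$th coordinate on the $m$th factor. Choose a set $I$ of $\delta$ indices with $(dy_i)_{i\in I}$ independent at $p$. By Lemma~\ref{lem:matroid}, for each $\sigma\in P$ the top form $\omega_\sigma=\bigwedge_m\bigwedge_{i\in\sigma I}dy_{m,i}$ is nonzero. Thus
\[
\Omega=\frac1{|P|}\sum_{\sigma\in P}\operatorname{div}\omega_\sigma+\sum_m\sum_{i<j}c_{ij}\operatorname{div}(y_{m,i}-y_{m,j})
\]
is $\QQ$-linearly equivalent to $K_{X'}$. Let $v$ be the order of vanishing along a prime divisor of $X'$, let $e$ be its ramification index over $X$, and let $\lambda=v(\psi^*\mathcal H)$. By the Hurwitz formula it suffices to show that
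\begin{equation}\label{eq:order}
v(\Omega)+(Ma+1)\lambda\ge e-1.
\end{equation}

Let $n_{m,i}=\max(0,-v(y_{m,i}))$. Gauss's lemma gives $\sum_in_{m,i}\le\lambda$ for each $m$. A wedge of logarithmic differentials has at most a simple pole, so $v(\omega_\sigma)\ge-1-\sum_m\sum_{i\in\sigma I}n_{m,i}$. Each index lies in $\sigma I$ for a proportion $\delta/q$ of the $\sigma$. Also $v(y_{m,i}-y_{m,j})\ge-n_{m,i}-n_{m,j}$. Hence $v(\Omega)\ge-1-Ma\lambda$. If $\lambda>0$ then $\lambda\ge e$, and \eqref{eq:order} follows.

Suppose that $\lambda=0$, so that all the $y_{m,i}$ and $\omega_\sigma$ are regular. The inertia group $\Gamma\le P^M$ is cyclic of order $e$. Let $i\ne j$, and suppose that exactly $d>0$ elements $g=(g_m)$ of $\Gamma$ satisfy $g_mi=j$. Then $y_{m,i}-y_{m,j}$ vanishes along the divisor and is fixed by a subgroup of $\Gamma$ of order $d$. Its order of vanishing is therefore a positive multiple of $d$. Summing gives
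\[
\sum_m\sum_{i<j}c_{ij}\,v(y_{m,i}-y_{m,j})\ge\frac12\sum_{1\ne g\in\Gamma}\sum_mc(g_m).
\]
Each $g\ne1$ contributes at least $1$ on the right, unless all its nontrivial components are exceptional involutions. This can happen only for the unique involution of $\Gamma$. In that case every $\sigma I$ contains two of the two-cycles of some component $g_m$, say $\{i,j\}$ and $\{i',j'\}$. Both $y_{m,i}-y_{m,j}$ and $y_{m,i'}-y_{m,j'}$ vanish along the divisor, hence so does the wedge of their differentials. Thus $v(\omega_\sigma)\ge1$ for all $\sigma$, and \eqref{eq:order} holds in this case too.

\emph{Step 2: choosing the slices.} Let $k=\lfloor Ma\rfloor+2$. If $k\ge M\delta$, the lemma follows from \eqref{eq:trivial}, so assume that $k<M\delta$. For a $k\times qM$ matrix $\Theta$, call the fibres of $\Theta\circ\pi$ \emph{slices}. By Bertini's theorem and adjunction, each component of a general slice has a smooth model in $X$ whose canonical class is the restriction of $K_X+k\mathcal H$. Since $k>Ma+1$, Step 1 shows that this restriction is big. So these components are of general type.

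Let $\mathcal E$ be the set of pairs $(z,\Theta)$ such that $z\in Y^M$ lies on a positive-dimensional subvariety of its slice which is not of general type and has degree within the bound of Lemma~\ref{lem:BLF}. The slices of all varieties $Y$ of bounded degree belong to a single algebraic family. By the second part of (DW), $\mathcal E$ is a fibre of a fixed constructible set, so its closure has bounded degree. By the first part of (DW), $\mathcal E$ is not dense. We may therefore fix $\Theta$ with bounded integer entries so that the corresponding points $z$ lie in a proper subvariety $E\subset Y^M$ of bounded degree. We replace $E$ by the intersection of its conjugates over $F$, which has the same $F$-points.

\emph{Step 3: counting.} Since $\Sigma'$ is $2M$-spread, fixing one factor at a time shows that $E$ contains a proportion at most $M/(2M)$ of $(\Sigma')^M$. By Lemma~\ref{lem:BLF}, each slice has $O(1)$ $F$-points outside $E$. On $(\Sigma')^M$ the map $\Theta\circ\pi$ takes values in $L(cu)^k$. Hence $(\#\Sigma')^M\ll h(u)^k\le h(u)^{Ma+2}$.
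\end{proof}

\begin{proposition}\label{prop:small}
If $P$ has admissible weights, then $\#\mathcal P(u)\ll h(u)^{1+R+\eps}$. Every primitive solvable group is $4$-small.
\end{proposition}

\begin{proof}
Take $M>2/\eps$. By Lemma~\ref{lem:regular} it suffices to bound a subset which is $2M$-spread on a variety $Z$ of bounded degree, and we may assume that $\delta=\dim Z\ge1$. The first statement now follows from Lemma~\ref{lem:slices}. For the second we may assume that $q\ge5$, and we must find weights as in that lemma with $\delta/q+R\le4-3/q$.

Write $P=V\rtimes P_0$, acting on $V=\mathbb F_p^d$, where $P_0\le\mathrm{GL}(V)$ is irreducible and solvable. The fixed points of an element form an affine subspace or the empty set. Unless $p=2$ and some element has a hyperplane of fixed points, every $g\ne1$ moves at least $2q/3$ points. The constant weight $3/q$ is then admissible and has $R=3-3/q$, as required.

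In the remaining case, an element with a hyperplane of fixed points is an involution $x\mapsto x+\lambda(x)\xi$. Here $\lambda$ is affine, and the linear part is a transvection in $P_0$ with centre $\xi$. Every other $g\neq1$ moves at least $3q/4$ points. Let $\mathcal C$ be the set of centres of transvections in $P_0$. We claim that $d$ is even and $\#\mathcal C\le3d/2$.

By irreducibility the Fitting subgroup $\Phi$ of $P_0$ has odd order, and by solvability it contains its centralizer. So a transvection $\theta\in P_0$ has a commutator $z=\theta\theta^x\ne1$ with some $x\in\Phi$, and $z\in\Phi$. The space $U_z=(z-1)V$ lies in the span of the centres of $\theta$ and $\theta^x$. As $z$ has odd order, $U_z$ is a plane, it contains the centre of $\theta$, and $z$ has order $3$. Two elements $z,z'\in\Phi$ of this kind generate a $3$-group acting faithfully on $U_z+U_{z'}$. Since $27\nmid|\mathrm{GL}_4(\mathbb F_2)|$, they commute. Hence either $U_{z'}=U_z$ or $z$ fixes $U_{z'}$ pointwise. The sum of the distinct planes $U_z$ is therefore direct. It is $P_0$-stable, so it equals $V$, and the claim follows.

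Put $c_{ij}=4/q$ if $i-j\in\mathcal C$, and $c_{ij}=8/(3q)$ for all other $i\neq j$. These weights are admissible, and
\[
R\le\frac{8(q-1)+6d}{3q}.
\]
If $d\ge6$ then $6d\le q-1$, so $R\le3-3/q$. If $d=4$ then $R\le3$, which suffices when $\delta\le13$. If $d=4$ and $\delta\ge14$, use instead the constant weight $1/6$, for which $R=5/2$. The only elements $g\neq1$ with $c(g)<2$ are involutions with four two-cycles, and $4\ge q-\delta+2$. Lemma~\ref{lem:slices} therefore applies, and $\delta/q+R\le7/2$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:sharp}, \ref{thm:absolute} and~\ref{thm:towers}}

We begin with the lower bounds. In a wreath product $A\wr B$, the group $A$ acts within the blocks.

\begin{lemma}\label{lem:lower}
Let $W$ be an iterated wreath product of symmetric groups, possibly trivial. Then $W$ is the Galois group of a polynomial over $\QQ$. If $k\ge2$ and $F$ is a number field of degree $\nu$ with Galois group $G_0\le S_\nu$, then $N(W\wr S_k\wr G_0,H)\gg_{F,W,k}H^k$ for large $H$.
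\end{lemma}

\begin{proof}
We first find a monic $p\in\ZZ[t]$ which is a composition of polynomials and has geometric monodromy group $W$. Suppose that $p_1$ has monodromy $W_1$, and let $p_2=t^q-t+c$, which has simple critical points and distinct critical values. For all but finitely many $c\in\ZZ$, the critical values of $p_2$ have distinct images under $p_1$, and none of these images is a critical value of $p_1$. The monodromy group of $p_1\circ p_2$ then contains a transposition within a block, and the stabilizer of that block induces $S_q$ on it. So this group is $S_q\wr W_1$. Induction gives $p$, and Hilbert's irreducibility theorem gives the first statement.

Now let $f=N_{F/\QQ}(g\circ p)$, where $g\in O_F[t]$ is monic of degree $k$. Regard the $k\nu$ coordinates of the coefficients of $g$ in an integral basis as indeterminates. The $k\nu$ roots of the conjugates of $g$ are then algebraically independent, so $f$ has geometric Galois group $(W\wr S_k)^\nu$ and arithmetic Galois group $W\wr S_k\wr G_0$. By the quantitative Hilbert irreducibility theorem \cite[\S3.4]{Se}, almost all integral specializations of size at most $cH^{1/\nu}$ have the same group. If $c$ is small in terms of $F$, $p$ and $k$, they have height at most $H$. There are $\gg H^k$ of them, and each $f$ arises from $O(1)$ polynomials $g$.
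\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The primitive components of a solvable group are solvable, so they are $4$-small by Proposition~\ref{prop:small}. Proposition~\ref{prop:max} gives the upper bound. For the lower bound, apply Lemma~\ref{lem:lower} with $W$ trivial, $k=4$ and $F$ cyclic of degree $n/4$.

For the last statement we use the fact that every primitive group of degree $q$ other than $A_q$ and $S_q$ has admissible weights with $R<6$ \cite[proof of Theorem~1.3]{BP}. If $q>\kappa\ge8$ then $1+R<7\le\kappa-(\kappa-1)/q$. So all primitive components of $G$ are $\kappa$-small, and Proposition~\ref{prop:max} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:absolute}]
By a theorem of Seress \cite{Ser}, every primitive solvable group has a base of size at most $4$. It therefore suffices to prove the general statement, with
\[
C=C(b)=2c_b(b+1)\bigl(\log_2(b+1)+7\bigr)+1,
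\]
which is less than $2\cdot10^5$ for $b=4$.

Consider the algebraic integers $\alpha$ of degree $n$ with $\Mah(\alpha)\le X$, where $X\ge2$, for which there is a tower
\[
\QQ=K_0\subsetneq K_1\subsetneq\dots\subsetneq K_s=\QQ(\alpha)
\]
such that the Galois group of each step has a base of size at most $b$. We show by induction on $n$ that there are $O(X^C)$ of them. The case $n=1$ is clear.

Let $n>1$. Choose a dyadic box of $K_s$ of size $O(X)$ containing $\alpha$, and take its norms to the fields $K_i$. By \S\ref{sec:boxes} we obtain, for $0\le i<s$, integral primitive elements $\alpha_{i+1}$ of $K_{i+1}$ and dyadic generating boxes $u_i$ of $K_i$. They satisfy $\alpha_s=\alpha$ and $|u_i|\ll X$, and the minimal polynomial $f_i$ of $\alpha_{i+1}$ over $K_i$ has coefficients in $L(u_i)$. Let $w_i\ge u_i$ be the box given by Proposition~\ref{prop:step}, and put $\rho_i=\rho(w_i)$. Then $|w_i|\ll X^{b+1}$, so Lemma~\ref{lem:castelnuovo} gives a constant $c_0\ge1$ with
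\[
D_{K_i}\le c_0X^{4(b+1)/\rho_i}\qquad(0\le i<s).
\]

Let $j<s$ be the largest index with $D_{K_j}\le c_0X^{1/2}$; it exists because $D_{K_0}=1$. For $j<i<s$ we have $[K_i:K_{j+1}]\ge2^{i-j-1}$, and hence
\[
c_0X^{1/2}<D_{K_{j+1}}\le D_{K_i}^{1/[K_i:K_{j+1}]}\le c_0X^{4(b+1)2^{j+1-i}/\rho_i}.
\]
Thus $\rho_i\le8(b+1)2^{j+1-i}$. Since also $\rho_i\le1$ for every $i$, we obtain
\begin{equation}\label{eq:decay}
\sum_{i=j}^{s-1}\rho_i\le\log_2(b+1)+7.
\end{equation}

There are $O(1)$ choices for $j$, the degrees of the fields, the groups of the steps, and the numbers $\rho_i$. By Minkowski's theorem, as in the usual proof of Hermite's theorem, $K_j$ has an integral generator of Mahler measure $O(D_{K_j})$. By induction there are therefore $O(X^{C/2})$ choices for $K_j$.

Given $K_i$ with $i\ge j$, there are $O(X^\eps)$ choices for $u_i$. By Proposition~\ref{prop:step} there are then $O(X^{c_b(b+1)\rho_i+\eps})$ choices for $f_i$, and so for $\alpha_{i+1}$ and $K_{i+1}$. By \eqref{eq:decay} the number of $\alpha$ is $O(X^{C/2+(C-1)/2+\eps})$, which is $O(X^C)$.
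\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:towers}]
A group of degree at most $k$ is $k$-small by definition, so the upper bounds follow from Proposition~\ref{prop:max}. Let $G=S_{q_1}\wr\dots\wr S_{q_s}$. Its only blocks are the natural ones, so its primitive components are the groups $S_{q_i}$ and $k=\max q_i$. Write $G=W\wr S_k\wr G_0$, where $W$ and $G_0$ are iterated wreath products of symmetric groups, possibly trivial. Lemma~\ref{lem:lower} provides a field $F$ with group $G_0$, and then gives $N(G,H)\gg H^k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBM} L.~Bary-Soroker, O.~Ben-Porath and V.~Matei, Probabilistic Galois theory: the square discriminant case, \emph{Bull. Lond. Math. Soc.} 56 (2024), 2162--2177.

\bibitem{BP} O.~Ben-Porath, Enumerative Galois theory via uniform Bombieri--Lang, arXiv:2612.46628.

\bibitem{Bh} M.~Bhargava, Galois groups of random integer polynomials and van der Waerden's conjecture, \emph{Ann. of Math.} 201 (2025), 339--377.

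\bibitem{BO} S.~Bhattacharya and A.~O'Desky, On monic abelian trace-one cubic polynomials, arXiv:2310.17831.

\bibitem{BoP} E.~Bombieri and J.~Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989), 337--357.

\bibitem{CD1} S.~Chow and R.~Dietmann, Enumerative Galois theory for cubics and quartics, \emph{Adv. Math.} 372 (2020), 107282.

\bibitem{CD2} S.~Chow and R.~Dietmann, Towards van der Waerden's conjecture, \emph{Trans. Amer. Math. Soc.} 376 (2023), 2739--2785.

\bibitem{HLX} X.-D.~Hou, K.~H.~Leung and Q.~Xiang, A generalization of an addition theorem of Kneser, \emph{J. Number Theory} 97 (2002), 1--9.

\bibitem{LP} M.~Larsen and R.~Pink, Finite subgroups of algebraic groups, \emph{J. Amer. Math. Soc.} 24 (2011), 1105--1158.

\bibitem{OD} A.~O'Desky, Integral points on singular toric varieties and cyclic normal polynomials, arXiv:2410.00762.

\bibitem{PW} J.~Pila and A.~J.~Wilkie, The rational points of a definable set, \emph{Duke Math. J.} 133 (2006), 591--616.

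\bibitem{PSS} A.~Postnikov, B.~Shapiro and M.~Shapiro, Algebras of curvature forms on homogeneous manifolds, \emph{Amer. Math. Soc. Transl. Ser. 2} 194 (1999), 227--235.

\bibitem{Ser} \'A.~Seress, The minimal base size of primitive solvable permutation groups, \emph{J. London Math. Soc.} 53 (1996), 243--255.

\bibitem{Se} J.-P.~Serre, \emph{Topics in Galois theory}, Jones and Bartlett, 1992.

\bibitem{Ve} S.~Vemulapalli, Bounds on successive minima of orders in number fields and scrollar invariants of curves, arXiv:2207.10522.

\bibitem{Vi} E.~Viehweg, Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces, \emph{Adv. Stud. Pure Math.} 1 (1983), 329--353.

\bibitem{Wi} M.~Widmer, On number fields with nontrivial subfields, \emph{Int. J. Number Theory} 7 (2011), 695--720.

\end{thebibliography}

\end{document}
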